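# Graphs of thickness two have unbounded geometric thickness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eppstein proved in 2002 that graphs of thickness three can have arbitrarily large geometric thickness, and asked whether the same holds for thickness two. We show that it does. For every $k$ there is a union of two series-parallel graphs such that every straight-line drawing of it, and more generally every simple $x$-monotone drawing, has $k$ pairwise crossing edges. The same method proves a conjecture of Dujmović and Wood on geometric antithickness.

## 1. Introduction

The *thickness* $\theta(G)$ of a graph $G$ is the least number of planar graphs whose union is $G$. The *geometric thickness* $\bar\theta(G)$ is the least number of colours in an edge-coloured straight-line drawing of $G$ in which no two edges of the same colour cross. By Fáry's theorem, $\theta=1$ implies $\bar\theta=1$.

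**Previous results.** Let $H_n$ be the inclusion graph of the singletons and triples of an $n$-element set. It has thickness at most three, and Eppstein [8] proved that $\bar\theta(H_n)$ is unbounded. He asked [8, Section 6, Question 2]:

> Can $\bar\theta(G)$ be unbounded when $\theta(G)=2$?

Dujmović and Wood restated this as an open problem in [4] and [5]. To my knowledge, the best lower bound known for graphs of thickness two was $\bar\theta\ge3$. It holds for $K_{6,8}$ (Dillencourt, Eppstein and Hirschberg [3]) and for some 2-degenerate graphs (Jain, Ricci, Rollin and Schulz [11]). The counting method of Barát, Matoušek and Wood [1] gives 9-regular graphs of unbounded geometric thickness, but does not reach thickness two.

Several subclasses of the thickness-two graphs have small geometric thickness. We have $\bar\theta\le2$ for maximum degree four [7], $\bar\theta\le4$ for 2-degenerate graphs [11], and $\bar\theta=O(\log n)$ for $n$-vertex graphs of arboricity two [6].

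**New results.** A drawing is *simple monotone* if:

- every edge is the graph of a continuous function on an interval;
- no edge contains a vertex other than its ends;
- any two edges have at most one common point, which is a common end or a proper crossing.

We assume general position: no three edges cross at one point, and all vertices and crossings have distinct abscissas. Every straight-line drawing becomes such a drawing after a small perturbation that does not change which edges cross.

**Theorem 1.** *For every $k$ there is a finite graph $G$, which is the union of two graphs of treewidth at most two, such that every simple monotone drawing of $G$ has $k$ pairwise crossing edges. In particular, $\theta(G)\le2$ and $\bar\theta(G)\ge k$.*

This answers Eppstein's question. Applied with $2k-1$ in place of $k$, it also gives two planar graphs on the same vertex set such that, in every simultaneous straight-line drawing, one of them has $k$ pairwise crossing edges. See [2] for this relaxation of simultaneous embedding.

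**Theorem 2.** *For every $k$ and all sufficiently large $n$, every simple monotone drawing of $H_n$ has $k$ pairwise disjoint edges.*

A *thrackle* is a drawing in which every two edges meet exactly once. Theorem 2 shows that the number of thrackles needed to cover a straight-line drawing of $H_n$ is unbounded. In other words, $H_n$ has unbounded *geometric antithickness*, as conjectured by Dujmović and Wood [5, Section 1.3].

**Method.** We use the idea by which Paul, Salazar and Weinberger [12] found rotation systems with no simple drawing in a given surface. They take a family of graphs that is closed under restricting its index set, and apply Ramsey's theorem until the crossing pattern is uniform: which edges cross, from which side, and in which order. They then treat crossings as vertices and rule out every uniform pattern.

We apply this scheme to recursively nested copies of $K_{2,n}$. Their last step uses Euler's formula. Ours uses the fact that, in a uniform pattern, at most two indices can govern the local orders at any vertex or crossing (Lemma 6). This fact first determines the left-to-right order of the vertices (Section 5), and then forces a large crossing family (Section 6).

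Ramsey's theorem is also central in [8], and Lemma 6 is an abstract form of the grid obstruction used there. The idea of trapping later vertices in an initial grid appears in [11].

## 2. The graph

Let $I$ and $J$ be disjoint sets, whose elements we call *parameters*. We define a graph $G(I,J)$ with red and blue edges. Each vertex $v$ has a finite *support* $S(v)\subseteq I\cup J$. The support of an edge is the union of the supports of its ends.

1. For $i\in I$ and $j\in J$ there are vertices $a_i,b_j,u_{ij}$, with supports $\{i\},\{j\},\{i,j\}$. There is a red edge $a_iu_{ij}$ and a blue edge $b_ju_{ij}$.
2. For every red edge $e$ and blue edge $f$ with disjoint supports, there is a new vertex $[e,f]$ with support $S(e)\cup S(f)$. It is joined in red to both ends of $e$, and in blue to both ends of $f$.

Rule 2 is applied recursively, once to each eligible pair. Supports strictly grow, so $G(I,J)$ is finite when $I$ and $J$ are finite. We write $G_n$ for this graph when $|I|=|J|=n$. For $I'\subseteq I$ and $J'\subseteq J$, the vertices supported in $I'\cup J'$ induce $G(I',J')$.

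Vertices other than the $a_i$ and $b_j$ are *inner*. Every edge has an inner end. Put
$$\operatorname{row}(a_i)=\operatorname{row}(u_{ij})=i,\qquad \operatorname{col}(b_j)=\operatorname{col}(u_{ij})=j.$$
The vertex $[e,f]$ inherits the common row of the ends of $e$ and the common column of the ends of $f$. The row and column of a vertex belong to its support. The disjointness condition in Rule 2 therefore gives:

**(A)** The ends of a red edge have the same row and, if both are inner, different columns. The ends of a blue edge have the same column and, if both are inner, different rows.

**Lemma 3.** *The red and blue subgraphs of $G_n$ have treewidth at most two, and hence are planar.*

*Proof.* List the vertices by nondecreasing size of support. Each vertex has at most two earlier red neighbours, and if it has two, they are joined by a red edge. So the red graph is a subgraph of a 2-tree. The same holds for blue. ∎

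Fix $k\ge2$. Through Section 6 we assume, for a contradiction, that **every $G_n$ has a simple monotone drawing with no $k$ pairwise crossing edges.** Call such drawings *admissible*.

## 3. A uniform pattern

A *point* of a drawing is a vertex or a crossing. The crossing of $e$ and $f$ has support $S(e)\cup S(f)$. We write $p<q$ if $p$ is to the left of $q$. An edge *spans* a point if that point is strictly between its ends in the order $<$.

The *pattern* of a drawing records:

- which pairs of edges cross;
- the order $<$ on the points;
- for each edge and each point it spans, whether the point is above, on, or below the edge.

From now on $I$ and $J$ are disjoint copies of $\mathbb Q$. Let $\Gamma$ be the group of permutations of $I\cup J$ that restrict to increasing bijections of $I$ and of $J$. It acts on $G(I,J)$. The image $X^\gamma$ of a vertex or edge $X$ depends only on the restriction of $\gamma$ to $S(X)$.

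**Lemma 4.** *There is a $\Gamma$-invariant pattern on $G(I,J)$ whose restriction to every finite $G(I',J')$ is the pattern of an admissible drawing.*

*Proof.* We use the product Ramsey theorem [10]. Given $r\le m$ and a number of colours, there is an $n$ with the following property. For every colouring of the ordered pairs of $r$-subsets of $[n]$, there are $m$-sets $A,B\subseteq[n]$ such that $\binom Ar\times\binom Br$ is monochromatic.

Take an admissible drawing of $G_n$, with both parameter sets ordered. Colour each pair $(I',J')$ of $r$-subsets by the pattern of $G(I',J')$, identified with $G_r$ by the increasing bijections. The number of colours depends only on $r$. For large $n$, applying the theorem for $r=1,\dots,m$ gives an admissible drawing of $G_m$ in which each of these colourings is constant. Call the pattern of such a drawing *uniform*.

For each $m$ the set of uniform patterns on $G_m$ is finite and nonempty. Each of them restricts to a unique uniform pattern on $G_{m-1}$. König's infinity lemma gives uniform patterns $P_1,P_2,\dots$ such that each $P_m$ restricts to $P_{m-1}$. Give $G(I',J')$ the pattern $P_m$ whenever $I'\subset I$ and $J'\subset J$ both have size $m$. These assignments are consistent and $\Gamma$-invariant. ∎

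Fix this pattern. Each geometric deduction below involves finitely many edges at a time, so it can be carried out in an actual admissible drawing. In particular, if two noncrossing edges have horizontal ranges whose interiors overlap, then one is above the other throughout the overlap, except at a common end. The pattern determines which one.

## 4. Leading parameters

Fix a finite set $F$ of *frozen* parameters. All other parameters are *free*.

Given finitely many points and edges, choose pairwise disjoint open intervals $N_s\ni s$, one for each parameter $s$ in their supports or in $F$. A *perturbation* $\alpha$ chooses a value $\alpha(s)\in N_s$ for each such $s$, with $\alpha(s)=s$ for $s\in F$. It extends to an element of $\Gamma$, so it maps each given object $X$ to an object $X^\alpha$, which we call a *copy* of $X$. The copies of $X$ correspond bijectively to the product of the intervals $N_s$ over the free $s\in S(X)$.

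Invariance gives:

**(U)** Every relation in the pattern between $X^\alpha$ and $Y^\beta$ depends only on the signs of the numbers $\beta(s)-\alpha(s)$.

The dependence on these signs is the same for every choice of intervals. Consequently the notions defined in this section do not depend on the intervals, and they are respected by all elements of $\Gamma$ that fix $F$.

The next lemma is a weak form of the lexicographic Ramsey theorem; see Fishburn and Graham [9].

**Lemma 5.** *Let $\prec$ be a linear order on a product of $d\ge1$ open rational intervals. Suppose that whether $\alpha\prec\beta$ depends only on the signs of the coordinates of $\beta-\alpha$. Then there are a unique coordinate $s$ and a sign $\varepsilon$ such that $\varepsilon(\beta(s)-\alpha(s))>0$ implies $\alpha\prec\beta$.*

We call $s$ the *lead* of the order.

*Proof.* Identify each interval with $\mathbb Q$ by an increasing bijection, and put $P=\{v\in\mathbb Q^d:0\prec v\}$. Then $P$ is closed under addition and under multiplying any one coordinate by a positive rational. It does not contain $0$, and it contains exactly one of $v,-v$ for every $v\ne0$.

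Suppose that no coordinate works. Then for each $s$, the set $P$ contains a vector with positive $s$-coordinate and a vector with negative $s$-coordinate. We can rescale the entries of these $2d$ vectors by positive factors so that their sum is $0$. This contradicts $0\notin P$.

Uniqueness holds because different coordinates can be varied independently. ∎

For a point $p$ with a free parameter, let $\xi(p)$ be the lead of the left-to-right order on its copies.

An edge is *active* if both of its ends have a free parameter. An active edge with ends $p<q$ is *long* if every copy of $p$ is to the left of every copy of $q$.

Let $c$ be a point on a long edge $e$, either an end or a crossing, and let $s$ be a free parameter. We say that $e$ *sorts $c$ by $s$* if there is a sign $\varepsilon$ such that, whenever $e^\beta$ spans $c^\alpha$,
$$
c^\alpha\text{ is }\begin{cases}\text{above }e^\beta&\text{if }\varepsilon(\alpha(s)-\beta(s))>0,\\ \text{below }e^\beta&\text{if }\varepsilon(\alpha(s)-\beta(s))<0.\end{cases}
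$$

**Lemma 6.** *Suppose that a point $c$ lies on long edges $e$ and $f$, which sort it by $s$ and $t$ respectively. Then $s,t,\xi(c)$ are not pairwise distinct.*

*Proof.* Suppose they are, and put $r=\xi(c)$. Fix $r_1<r_2$ in $N_r$. For $m=1,2$, let $C_m$ be the set of copies $c^\alpha$ with $\alpha(r)=r_m$. One of $C_1,C_2$ lies entirely to the left of the other.

We first find a copy of $e$ that spans all of $C_1\cup C_2$. Let $p<q$ be the ends of $e$.

- Suppose every copy of $c$ is to the right of every copy of $p$. Choose $\beta(r)$ so that $c^\beta$ is to the right of $C_1\cup C_2$. Then $e^\beta$ spans $C_1\cup C_2$.
- Otherwise, $c^\alpha\le p^\beta$ for some $\alpha,\beta$. By (U), for every $\alpha'$ there is a $\beta'$ with $c^{\alpha'}\le p^{\beta'}$. Since $e$ is long, every copy of $c$ is then to the left of every copy of $q$. Choose $\beta(r)$ so that $c^\beta$ is to the left of $C_1\cup C_2$. Again $e^\beta$ spans $C_1\cup C_2$.

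In the same way, some copy $f^\gamma$ spans $C_1\cup C_2$.

The values $\alpha(r),\alpha(s),\alpha(t)$ can be chosen independently. Hence each $C_m$ contains a point above $e^\beta$ and below $f^\gamma$, and another point below $e^\beta$ and above $f^\gamma$. The two edges meet at an abscissa between those of these two points. This gives one intersection for $C_1$ and a different one for $C_2$, contradicting simplicity. ∎

Lemma 6 did not use the absence of $k$ pairwise crossing edges. We use it now.

**Lemma 7.** *Let $e$ be an edge.*

*(a) No two copies of $e$ cross.*

*(b) Let $\gamma\in\Gamma$. Suppose that, in each of $I$ and $J$, all parameters of one of $e,e^\gamma$ precede all parameters of the other. Then $e$ and $e^\gamma$ do not cross.*

*Proof.* In both cases there are $k$ images of $e$, any two of which form a $\Gamma$-image of the given pair. For (a), with the pair $e^\alpha,e^\beta$, choose in each $N_s$ a sequence of $k$ values that is increasing, constant or decreasing according to the sign of $\beta(s)-\alpha(s)$. For (b), use $k$ successive blocks in each of $I$ and $J$, in the appropriate directions. If the given pair crossed, these $k$ edges would cross pairwise. ∎

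The copies of a long edge $e$ do not cross, and any finitely many of them are cut by a common vertical line. So they are linearly ordered from bottom to top. Let $\lambda(e)$ be the lead of this order. Since $c^\alpha$ lies on $e^\alpha$ whenever $c$ lies on $e$, **a long edge $e$ sorts each of its points by $\lambda(e)$.**

**Lemma 8.** *Let $e$ be an active edge with ends $p<q$.*

*(a) If $\xi(p)\ne\xi(q)$, then $e$ is long.*

*(b) If $e$ is long, then $\lambda(e)\in S(p)\cap S(q)$.*

*Proof.* (a) Suppose that $q^\beta\le p^\alpha$. As the two leads differ, there is a perturbation $\gamma$ with both $q^\gamma<q^\beta$ and $p^\alpha<p^\gamma$. Then $q^\gamma<p^\gamma$, contradicting invariance.

(b) Take two copies $p^\beta<p^\alpha$. Then $e^\beta$ spans $p^\alpha$. If $s=\lambda(e)$ were not in $S(p)$, we could move $\alpha(s)$ to either side of $\beta(s)$ without changing $p^\alpha$. This point would then be both above and below $e^\beta$. The argument for $q$ is symmetric. ∎

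For an active edge $e=pq$ that is not long, define $\lambda(e)=\xi(p)=\xi(q)$. For a vertex $v$ with a free parameter, put
$$L(v)=\{\xi(v)\}\cup\{\lambda(e): e\text{ is an active edge at }v\}.$$
An active edge at $v$ whose lead differs from $\xi(v)$ is long. Lemmas 6 and 8 therefore give:

**(B)** The set $L(v)$ consists of at most two free parameters, and $L(v)\subseteq S(v)$. For every active edge $pq$ we have $\lambda(pq)\in L(p)\cap L(q)$.

## 5. The left-to-right order is forced

In this section $F=\varnothing$ unless stated otherwise. Thus every edge is active.

**Lemma 9.** *The lead of a red edge is the row of its ends, and the lead of a blue edge is the column of its ends. For every inner vertex $v$ we have $L(v)=\{\operatorname{row}(v),\operatorname{col}(v)\}$.*

*Proof.* We use induction along the construction. By (B), $L(a_i)=\{i\}$ and $L(b_j)=\{j\}$. Hence $a_iu_{ij}$ has lead $i$, the edge $b_ju_{ij}$ has lead $j$, and $L(u_{ij})=\{i,j\}$.

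Now let $v=[e,f]$ with $e=pq$. The two red edges created with $v$ have leads in $S(e)$, and the two blue ones have leads in $S(f)$. These sets are disjoint and $|L(v)|\le2$. So the two red edges have the same lead, which lies in $L(p)\cap L(q)$. By induction and (A), this intersection is $\{\operatorname{row}(v)\}$. Symmetrically, both blue edges have lead $\operatorname{col}(v)$. ∎

### Positions

By invariance, either $\xi(u_{ij})=j$ for all $i,j$, or $\xi(u_{ij})=i$ for all $i,j$. The construction is symmetric under exchanging $I$ with $J$ and red with blue. We may also reverse the order of $J$. Taking $N_i=I$ and $N_j=J$, we may therefore assume
$$u_{ij}<u_{i'j'}\quad\text{whenever }j<j'.\tag{1}$$

Let $p$ be a point and let $j\in J\setminus S(p)$. Then $p$ is on the same side of all the vertices $u_{ij}$, $i\in I$. Indeed, if $u_{ij}<p<u_{i'j}$, invariance gives $u_{ij'}<p$ for $j'$ slightly larger than $j$, contradicting (1).

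By invariance, this side is constant on each interval of $J\setminus S(p)$. By (1), it changes at most once as $j$ increases. Hence there is a unique *position*
$$\operatorname{pos}(p)\in(S(p)\cap J)\cup\{-\infty,+\infty\}$$
such that $u_{ij}<p$ for $j<\operatorname{pos}(p)$, and $p<u_{ij}$ for $j>\operatorname{pos}(p)$. Positions are respected by $\Gamma$, and $\operatorname{pos}(u_{ij})=j$. Moreover:

**(C)** If $\operatorname{pos}(p)<\operatorname{pos}(q)$, then $p<q$. Consequently, for any frozen set $F$, if $\operatorname{pos}(p)$ is a free parameter, then $\xi(p)=\operatorname{pos}(p)$.

Applying Lemma 6 at a crossing now gives:

**(D)** Let $F$ be any frozen set. Suppose that long edges $e,f$ with $\lambda(e)\ne\lambda(f)$ cross at $c$, and that $\operatorname{pos}(c)$ is a free parameter. Then $\operatorname{pos}(c)\in\{\lambda(e),\lambda(f)\}$.

For $F=\varnothing$, red edges have leads in $I$, whereas finite positions lie in $J$. Thus:

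**(E)** Two long red edges in different rows have no crossing of finite position.

### Guides

The edge $a_iu_{ij}$ is long by Lemma 8(a), and its lead is $i$. After reversing the order of $I$ if necessary, we have
$$a_iu_{ij}\text{ is below }a_{i'}u_{i'j'}\quad\text{whenever }i<i'.\tag{2}$$

All the $a_i$ have the same infinite position. Consider finitely many points of finite position. If $\operatorname{pos}(a_i)=-\infty$, a *guide of row $i$* for these points is an edge $a_iu_{ij}$ with $j$ larger than all their parameters in $J$. If $\operatorname{pos}(a_i)=+\infty$, we take $j$ smaller than all those parameters instead. A guide spans all the given points. By invariance, a point lies on the same side of all its guides of a given row.

Call an inner vertex $v$ *placed* if:

- $\operatorname{pos}(v)=\operatorname{col}(v)$;
- $v$ is above its guides of rows $i<\operatorname{row}(v)$, and below its guides of rows $i>\operatorname{row}(v)$.

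This notion is $\Gamma$-invariant, and each $u_{ij}$ is placed by (2). A red edge with a placed end $x$ is long, because its lead $\operatorname{row}(x)$ differs from $\xi(x)=\operatorname{col}(x)$.

**Lemma 10.** *Let $x,y$ be placed vertices in different rows. Let $R$ be a red edge with end $x$ that spans $y$. Then $y$ is above $R$ if and only if $\operatorname{row}(y)>\operatorname{row}(x)$.*

*Proof.* Take a guide $h$ for $x$ and $y$ whose row is strictly between their rows. Then $x$ and $y$ lie on opposite sides of $h$, and the one with the larger row is above it. Every point between $x$ and $y$ has finite position. By (E), the edge $R$ stays on the same side of $h$ as $x$ throughout this range. ∎

**Proposition 11.** *Every inner vertex is placed.*

*Proof.* We use induction along the construction. Let $v=[e,f]$. Let $x$ be an inner end of $e$ and $y$ an inner end of $f$; both are placed. Consider the red edge $R=xv$ and the blue edge $B=yv$.

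Suppose first that $\operatorname{pos}(v)$ is finite. By (C) and Lemma 9,
$$\operatorname{pos}(v)=\xi(v)\in L(v)\cap J=\{\operatorname{col}(v)\}.$$
By (E), $R$ crosses no guide of another row. So $v$ lies on the same side as $x$ of each common guide of another row, and $v$ is placed.

It remains to rule out an infinite position. The following two symmetries preserve (1), (2) and the property of being placed:

- reflection in a vertical line, together with reversal of $J$;
- reflection in a horizontal line, together with reversal of $I$.

By the first, we may assume that $\operatorname{pos}(v)=+\infty$. Then $B$ is long, and its lead is $\operatorname{col}(v)$. By the second, we may assume that copies of $B$ with smaller column are higher.

Choose three $\Gamma$-images $v_1,v_2,v_3$ of $v$ whose supports occupy disjoint blocks. In $J$ let the blocks occur in the order $1,2,3$, and in $I$ in the order $2,1,3$. Denote the corresponding images of $x,y,R,B$ by $x_m,y_m,R_m,B_m$. By Lemma 7(b), no two of the $R_m$ cross, and no two of the $B_m$ cross.

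We claim that $B_1$ is above $B_2$. Interpolate linearly, in finitely many small rational steps, between the parameters of $B_1$ and those of $B_2$. This gives a sequence of $\Gamma$-images of $B$ with increasing columns, each a copy of the preceding one. Each is therefore above the next. Their left ends have finite position and their right ends have position $+\infty$, so a common vertical line cuts them all. This proves the claim. Likewise, $B_2$ is above $B_3$.

The edge $R_1$ spans $x_2,y_2,y_3$. By Lemma 10, the vertices $x_2$ and $y_2$ are below $R_1$, while $y_3$ is above it. In particular, $R_2$ is below $R_1$.

The edge $B_2$ starts at $y_2$, below $R_1$. It passes above $y_3$, because it is above $B_3$. Hence $B_2$ crosses $R_1$ to the left of $y_3$, and by simplicity it stays above $R_1$ afterwards. From the abscissa of $y_3$ onwards, as long as all four edges continue, their order from top to bottom is therefore
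$$B_1,\ B_2,\ R_1,\ R_2.$$

If $v_1<v_2$, then $v_1$ is above $B_2$ as an end of $B_1$, and below $B_2$ as an end of $R_1$. If $v_2<v_1$, then $v_2$ is above $R_1$ as an end of $B_2$, and below $R_1$ as an end of $R_2$. Both cases are impossible. ∎

## 6. Proof of Theorem 1

Choose $m$ so that every 2-colouring of the pairs of $[m]$ has a monochromatic $k$-set. Take distinct $i_1,\dots,i_{3m}\in I$ and distinct $j_1,\dots,j_{3m}\in J$. Define
$$p_0=a_{i_1},\qquad p_1=u_{i_1j_1},\qquad p_n=[\,p_{n-2}p_{n-1},\ b_{j_n}u_{i_nj_n}\,]\quad(2\le n\le3m).$$
For $n\ge2$, the vertex $p_n$ is joined in red to $p_{n-1}$ and $p_{n-2}$. For $n\ge1$ we have $S(p_n)=\{i_1,\dots,i_n,j_1,\dots,j_n\}$, and Proposition 11 gives $\operatorname{pos}(p_n)=j_n$.

For $1\le t\le m$, write
$$o_t=p_{3t-2},\qquad w_t=p_{3t-1},\qquad z_t=p_{3t},$$
and let $g_t$ be the edge $o_tz_t$. We choose the order of the $j_n$ so that
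$$o_m<\dots<o_2<o_1<w_1<z_1<w_2<z_2<\dots<w_m<z_m.\tag{3}$$
Fix disjoint intervals $N_s$ around the $6m$ parameters.

For each $t$ we construct two copies $g_t^+,g_t^-$ of $g_t$, such that every later edge $g_{t'}$ crosses one of them. Fix $t$. Freeze all the $i_n$ together with $j_1,\dots,j_{3t-2}$, and put $j^*=j_{3t-1}$. In Steps 1–3, leads refer to this frozen set.

Let $E_t$ be the set of edges $p_np_{n+1}$ and $p_np_{n+2}$ with $n\ge3t-1$.

**Step 1. Every edge of $E_t$ is long and has lead $j^*$.**

By (C), $\xi(p_n)=j_n$ for $n\ge3t-1$. So all these edges are long by Lemma 8(a).

The only free parameter of $w_t$ is $j^*$. Hence (B) gives
$$L(w_t)=\{j^*\},\qquad \lambda(w_tz_t)=j^*,\qquad L(z_t)=\{j^*,j_{3t}\}.$$
We show by induction, for $n>3t$, that $p_{n-2}p_n$ and $p_{n-1}p_n$ have lead $j^*$, so that $L(p_n)=\{j^*,j_n\}$. Both leads belong to $S(p_{n-1})$, so both differ from $\xi(p_n)=j_n$. By (B) they are equal. Their common value lies in $L(p_{n-2})\cap L(p_{n-1})=\{j^*\}$, as required.

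**Step 2. Two barriers.**

Choose perturbations $\alpha^+,\alpha^-$ that both increase every $j_n$ with $n\ge3t$, and that move $j^*$ in opposite directions. Write $X^\pm$ for $X^{\alpha^\pm}$. By Step 1 we can name them so that $(w_tz_t)^+$ is above $w_tz_t$ and $(w_tz_t)^-$ is below it.

The path
$$\Pi=w_t\,z_t\,w_{t+1}\,z_{t+1}\cdots w_m\,z_m$$
has its edges in $E_t$, and runs from left to right by (3). Its copies $\Pi^\pm$ also run from left to right, and they end to the right of $z_m$.

Choose a vertex $q=u_{ij}$ with
$$\max\{j^*,\alpha^+(j^*),\alpha^-(j^*)\}<j<j_{3t}.$$
We claim that, to the right of $q$, no edge $e\in E_t$ meets an edge $f$ of $\Pi^\pm$.

These edges have no common end, since the supports of the ends of $e$ contain $j^*$ and those of $f$ do not. Both edges are long, and they have the distinct leads $j^*$ and $\alpha^\pm(j^*)$. A crossing to the right of $q$ would have position at least $j$. This position would be finite, because both ends of $e$ have finite position. By (3) and the choice of $j$, it would exceed every frozen parameter of $J$ and both leads. This contradicts (D), and proves the claim.

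At the abscissa of $q$, the path $\Pi$ is above $\Pi^-$ and below $\Pi^+$. By the claim, it stays between them all the way to $z_m$.

**Step 3. For each $t'>t$, the edge $g_{t'}$ crosses $g_t^+$ or $g_t^-$.**

The right end $z_{t'}$ of $g_{t'}$ lies on $\Pi$, and $g_{t'}\in E_t$. By Step 2, the part of $g_{t'}$ to the right of $q$ lies above $\Pi^-$ and below $\Pi^+$. Since $q<z_t^\pm<z_{t'}$, the vertex $z_t^+$ is above $g_{t'}$ and the vertex $z_t^-$ is below it.

By (3), $g_{t'}$ also spans $o_t$. All parameters of $o_t$ are frozen, so $g_t^\pm=o_tz_t^\pm$. One of these two edges has its ends on opposite sides of $g_{t'}$, and hence crosses it.

**Step 4. A crossing family.**

Carry out this construction for every $t\in[m]$, and let $g_t^\pm$ denote the edges obtained at stage $t$. Colour each pair $t<t'$ by a sign $\sigma$ such that $g_t^\sigma$ crosses $g_{t'}$.

Each of $g_{t'}^\pm$ arises from $g_{t'}$ by moving only $j_{3t'-1}$ and $j_{3t'}$ within their intervals. These two intervals contain no parameter of $g_t^\sigma$. By invariance, $g_t^\sigma$ therefore crosses both $g_{t'}^+$ and $g_{t'}^-$.

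By the choice of $m$, there is a set $T\subseteq[m]$ of size $k$ all of whose pairs have the same colour $\sigma$. The $k$ edges $g_t^\sigma$, $t\in T$, cross pairwise. This contradicts Lemma 4.

Thus some $G_n$ has no admissible drawing. Together with Lemma 3, this proves Theorem 1. ∎

## 7. Proof of Theorem 2

Suppose that, for arbitrarily large $n$, the graph $H_n$ has a simple monotone drawing with no $k$ pairwise disjoint edges. Repeat the proof of Lemma 4 with the ordinary Ramsey theorem. We obtain a pattern on the inclusion graph of the singletons and triples of $\mathbb Q$. It is invariant under increasing bijections, and each finite part of it is realized by such a drawing.

Regard each vertex as its own support, and freeze nothing. Lemma 6 applies unchanged. The argument of Lemma 7(a), with "disjoint" in place of "crossing", shows that any two copies of an edge meet.

Let $v$ be a triple, let $s\in v$, and consider the edge $e=pv$, where $p=\{s\}$. We claim that $e$ is long and sorts $v$ by $s$. By symmetry, assume $p<v$. If $v^\alpha<p^\beta$, then $e^\alpha$ and $e^\beta$ would be disjoint. So $e$ is long.

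If $\alpha(s)\ne\beta(s)$, then $e^\alpha$ and $e^\beta$ have no common end, so they cross exactly once. Their common horizontal range begins at $p^\alpha$ or $p^\beta$. Since $S(p)=\{s\}$, invariance shows that which edge is higher there depends only on the sign of $\alpha(s)-\beta(s)$. At the right end of the common range their order is reversed, so it too depends only on this sign. If $e^\beta$ spans $v^\alpha$, then the common range ends at $v^\alpha$. This proves the claim.

Thus the three edges at $v$ sort it by three different parameters. Two of these differ from $\xi(v)$, contradicting Lemma 6. ∎

## 8. Remarks

The same setup gives a short proof of Eppstein's theorem on $H_n$. If there were no $k$ pairwise crossing edges, the three edges at a triple $v$ would have its three elements as leads, contradicting (B).

Our proof gives no useful bound on the size of the graph in Theorem 1. It uses monotonicity throughout, and it needs two earlier neighbours of each colour at every new vertex. In particular, it does not decide whether graphs of arboricity two have bounded geometric thickness, a question raised in [4].

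## References

1. J. Barát, J. Matoušek and D. R. Wood, Bounded-degree graphs have arbitrarily large geometric thickness, *Electron. J. Combin.* 13 (2006), R3.
2. E. Di Giacomo, W. Didimo, G. Liotta, H. Meijer and S. K. Wismath, Planar and quasi-planar simultaneous geometric embedding, *Comput. J.* 58 (2015), 3126–3140.
3. M. B. Dillencourt, D. Eppstein and D. S. Hirschberg, Geometric thickness of complete graphs, *J. Graph Algorithms Appl.* 4(3) (2000), 5–17.
4. V. Dujmović and D. R. Wood, Graph treewidth and geometric thickness parameters, *Discrete Comput. Geom.* 37 (2007), 641–670.
5. V. Dujmović and D. R. Wood, Thickness and antithickness of graphs, *J. Comput. Geom.* 9 (2018), 356–386. arXiv:1708.04773.
6. C. A. Duncan, On graph thickness, geometric thickness, and separator theorems, *Comput. Geom.* 44 (2011), 95–99.
7. C. A. Duncan, D. Eppstein and S. G. Kobourov, The geometric thickness of low degree graphs, *Proc. SoCG 2004*. arXiv:cs/0312056.
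8. D. Eppstein, Separating thickness from geometric thickness, in *Towards a Theory of Geometric Graphs*, Contemp. Math. 342, AMS, 2004. arXiv:math/0204252.
9. P. C. Fishburn and R. L. Graham, Lexicographic Ramsey numbers, *J. Combin. Theory Ser. A* 62 (1993), 280–298.
10. R. L. Graham, B. L. Rothschild and J. H. Spencer, *Ramsey Theory*, 2nd ed., Wiley, 1990.
11. R. Jain, M. Ricci, J. Rollin and A. Schulz, On the geometric thickness of 2-degenerate graphs, *Proc. SoCG 2023*. arXiv:2302.14721.
12. R. Paul, G. Salazar and A. Weinberger, Rotation systems and simple drawings in surfaces, arXiv:2207.00312.
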